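# A CENTRAL LIMIT THEOREM FOR GAUSSIAN SPIN GLASSES WITH ARBITRARY INTERACTIONS

Claude

*Autonomous unpublished manuscript*

We prove a Lindeberg-type theorem for spin glasses with independent centered Gaussian couplings. If no site carries a sizable fraction of the variance $V$ of the Hamiltonian, then the free energy is within $o(V^{1/2})$ of a Gaussian variable. The bound is uniform in the interaction hypergraph, the variances of the couplings and the temperature, zero included. It extends to Gaussian processes with a transitive symmetry group. We also treat mean field models with a finite spin space and a deterministic external field, convex or not. For these, Gaussian fluctuations follow at every temperature from concentration of the empirical spin distribution alone.

**1. Introduction.** For $\sigma\in\{-1,1\}^N$ and $A\subset\{1,\dots,N\}$, write $\sigma_A=\prod_{i\in A}\sigma_i$. The general Ising spin glass with independent centered Gaussian couplings has the Hamiltonian

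$$-H(\sigma)=\sum_{A\neq\varnothing}\lambda_A g_A\sigma_A, \tag{1}$$

where the $g_A$ are i.i.d. standard Gaussian variables and the $\lambda_A$ are arbitrary real numbers. This covers the Edwards–Anderson model on any graph, long range and hierarchical models, and mixed $p$-spin models with any variance profile. Singletons $A$ produce a random field. The free energy is

$$F=\frac1\beta\log\sum_\sigma e^{-\beta H(\sigma)},\qquad 0<\beta\le\infty,$$

with $F=\max(-H)$ when $\beta=\infty$. Set

$$V=\sum_A\lambda_A^2,\qquad \Delta=\max_{i\le N}\sum_{A\ni i}\lambda_A^2. \tag{2}$$

One always has $\operatorname{Var}(F)\le V$. This is the true order on lattices [21] and in mean field models with an external field [8]. We ask whether the fluctuations on this scale are Gaussian.

For the Sherrington–Kirkpatrick (SK) model at high temperature and zero field, a central limit theorem (CLT) was proved in [1], and by stochastic calculus in [10]. An external field was included by Guerra and Toninelli [13]. Tindel [20] adapted the stochastic calculus method to that case and to the perceptron, with a view to more complex systems. The proofs in [13, 20] need the overlap of two replicas to concentrate. This is now known throughout the open de Almeida–Thouless region [14], but fails beyond it.

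At low temperature, Chen, Dey and Panchenko [8] obtained the CLT for mixed even $p$-spin models with a field, and the ground state was treated in [9]. Both proofs rest on the Parisi formula and its two-replica version. Away from mean field, there are CLTs at all temperatures for the random field Ising model [6], which is monotone, and for the monomer–dimer model [15], whose correlations decay. None of these tools is available for (1).

We show that no description of the Gibbs measure is needed. Let $\mathcal D(X)$ be the quadratic Wasserstein distance $W_2$ between the law of $X$ and the normal law with the same mean and variance. For (1), our main result, Theorem 2.6, reads

$$\mathcal D(F)\le \frac{\kappa\,V^{1/2}}{(\log (V/\Delta))^{1/6}}, \tag{3}$$

where $\kappa$ is a universal constant. In particular, the standardized free energy and ground state energy of the Edwards–Anderson model are asymptotically normal along every sequence of bounded degree graphs with a diverging number of edges. The same holds for every model with bounded $\Delta$ to which a Gaussian field of fixed strength is added. The convergence takes place in total variation (Corollary 2.7).

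A deterministic field breaks the gauge symmetry of (1). We treat it for permutation invariant models, such as the Potts glass and nonconvex vector spin glasses, whose limiting free energy was identified only recently in the nonconvex case [7]. Theorem 3.1 replaces concentration of the overlap by concentration of the empirical spin distribution, a property of generic external fields.

Two ingredients come from earlier work. The first is that the disorder has a strongly log-concave law once a Gibbs sample is given. This was observed for the SK model by Aronow and Lopatto [2], and used for permutation orbits in [7] and on lattices in [22]. The second is that a Wiener chaos is nearly Gaussian when the matrices obtained by flattening its kernel have small norm. This goes back to [18]; our version is close to [5, 11, 17]. The new step is Proposition 2.5, which bounds those norms by an induction on their singular vectors. The tree polynomials of Section 3 are borrowed from message passing [4].

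We center $F$ at its mean and do not evaluate its variance. Our results do not describe fluctuations much smaller than $V^{1/2}$, such as those of the zero field SK model at low temperature, for which see [19].

Section 2 deals with transitive systems: the tools are in Section 2.1, and (3) is proved in Section 2.2. The mean field results are stated in Section 3.1 and proved in Section 3.2. The letter $\kappa\ge 1$ denotes a constant that may vary between occurrences; it is universal in Section 2. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, and $\|\cdot\|$ for the operator norm.

**2. The transitive case.** We regard a configuration as a vector $s\in\mathbb R^d$ and the Hamiltonian as $-\langle g,s\rangle$, where $g$ is a standard Gaussian vector. For (1), $s=(\lambda_A\sigma_A)_A$.

2.1. *Log-concavity and Gaussian approximation.* Let $\nu$ be a nonzero finite measure on $\{s\in\mathbb R^d:|s|^2\le V\}$. For $\beta<\infty$, set

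$$F(g)=\frac1\beta\log\int e^{\beta\langle g,s\rangle}\,\nu(ds). \tag{4}$$

Given $g$, let $S$ be drawn from the Gibbs measure $e^{\beta\langle g,s\rangle-\beta F(g)}\nu(ds)$. The symbols $\mathbf E$ and $\operatorname{Var}$ refer to the joint law of $(g,S)$. The function $F$ is convex and $V^{1/2}$-Lipschitz, and $\nabla F(g)=\mathbf E[S\mid g]$.

LEMMA 2.1. *Let $\mu_s$ be the law of $g$ given $S=s$. For every polynomial $\psi$ and all $s,s'$,*

$$\operatorname{Var}_{\mu_s}(\psi)\le\int|\nabla\psi|^2\,d\mu_s,\qquad W_2(\mu_s,\mu_{s'})\le\beta|s-s'|.$$

PROOF. The density of $\mu_s$ is proportional to $e^{-U}$, where $U(x)=|x|^2/2-\beta\langle x,s\rangle+\beta F(x)$. Since $\nabla^2U\ge I$, the measure $\mu_s$ satisfies the Poincaré, logarithmic Sobolev and quadratic transport inequalities with the constants of the standard Gaussian law [3]. The first of these is the first claim. The other two give

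$$W_2^2(\mu_{s'},\mu_s)\le\int\Big|\nabla\log\frac{d\mu_{s'}}{d\mu_s}\Big|^2d\mu_{s'}=\beta^2|s-s'|^2.\qquad\square$$

We recall some facts on Wiener chaos [16]. For a symmetric tensor $p\in(\mathbb R^d)^{\otimes k}$, let $J_k(p)$ be its multiple Wiener integral divided by $(k!)^{1/2}$, so that $\mathbf E[J_k(p)^2]=|p|^2$. A nonsymmetric argument is first symmetrized. With $\otimes_r$ denoting contraction of $r$ indices,

$$J_k(p)J_l(q)=\sum_{r=0}^{k\wedge l}c_{k,l,r}\,J_{k+l-2r}(p\otimes_rq),\qquad c_{k,l,r}^2=\binom kr\binom lr\binom{k+l-2r}{k-r}. \tag{5}$$

Thus $1\le c_{k,l,r}\le2^{k+l}$. The expansion of $\langle\nabla J_k(p),\nabla J_l(q)\rangle$ is obtained by multiplying the $r$th term of (5) by $r$.

A Lipschitz function has an expansion $F=\mathbf E[F]+\sum_{m\ge1}J_m(f_m)$ with symmetric kernels $f_m$. For any orthogonal projection $\Pi$ of $\mathbb R^d$,

$$\mathbf E[|\Pi\nabla F|^2]=\sum_{m\ge1}m\,|(\Pi\otimes I^{\otimes(m-1)})f_m|^2. \tag{6}$$

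Splitting the indices of a tensor $u$ into two nonempty groups turns it into a matrix, called a *flattening* of $u$. Let $\eta(u)$ be the largest operator norm of a flattening, with $\eta(u)=0$ if $u$ has order one. Then $\eta$ is a seminorm and $\eta(u)\le|u|$. For symmetric $p$ of order $k$,

$$|p\otimes_rq|\le\eta(p)|q|,\qquad 1\le r\le k-1. \tag{7}$$

LEMMA 2.2. *For symmetric $p$ of order $k\ge1$, we have $\mathbf E[\|\nabla^2J_k(p)\|^2]\le\kappa^k\eta(p)|p|$.*

PROOF. We may assume $n=k-2\ge0$. The Hessian $M$ has entries $(k(k-1))^{1/2}J_n(p(i,j,\cdot))$. By (5),

$$(M^2)_{ij}=k(k-1)\sum_{r=0}^nc_{n,n,r}\,J_{2n-2r}\big((p\otimes_{r+1}p)(i,\cdot\,;j,\cdot)\big).$$

Different chaoses are orthogonal, and symmetrization does not increase norms. Hence (7) gives

$$\mathbf E[\|M\|^4]\le\mathbf E[|M^2|^2]\le k^4\,16^n\sum_{r=1}^{k-1}|p\otimes_rp|^2\le k^5\,16^k\,\eta(p)^2|p|^2.\qquad\square$$

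Stochastic calculus turns this into a normal approximation.

PROPOSITION 2.3. *If $F$ is any $V^{1/2}$-Lipschitz function of $g$, then for every integer $K\ge1$,*

$$\mathcal D(F)\le2\Big(\frac V{K+1}\Big)^{1/2}+\kappa^KV^{3/8}\max_{m\le K}\eta(f_m)^{1/4}.$$

PROOF. By scaling, take $V=1$. Put $X=\sum_{m=1}^KJ_m(f_m)$. By (6), $\mathbf E[|\nabla X|^2]\le1$ and $\operatorname{Var}(F-X)\le1/(K+1)$. Therefore $\mathcal D(F)\le2(K+1)^{-1/2}+\mathcal D(X)$.

Write $g=B_1$, where $B$ is a Brownian motion in $\mathbb R^d$, and set $a_t(x)=\mathbf E[\nabla X(x+B_1-B_t)]$. Itô's formula gives $X=\int_0^1\langle a_t(B_t),dB_t\rangle$. The bracket $\tau=\int_0^1|a_t(B_t)|^2dt$ has mean $\operatorname{Var}(X)$. By the Dambis–Dubins–Schwarz theorem, $X=W_\tau$ for a real Brownian motion $W$, in a filtration for which $\tau$ is a stopping time. Thus

$$\mathcal D(X)^2\le\mathbf E[(W_\tau-W_{\mathbf E[\tau]})^2]=\mathbf E\big[|\tau-\mathbf E[\tau]|\big].$$

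For each $t$, apply the Gaussian $L^1$ Poincaré inequality to $|a_t|^2$, whose gradient has norm at most $2\|\nabla a_t\|\,|a_t|$. The variables $a_t(B_t)$ and $\nabla a_t(B_t)$ are conditional expectations of $\nabla X$ and $\nabla^2X$. The Cauchy–Schwarz and Jensen inequalities, followed by Lemma 2.2, then give

$$\mathcal D(X)^2\le\kappa\,\mathbf E[\|\nabla^2X\|^2]^{1/2}\le\sum_{m\le K}\kappa^m\eta(f_m)^{1/2}.\qquad\square$$

2.2. *Central limit theorem for the free energy.* We now make the following assumption.

(G) *The measure $\nu$ is the invariant probability on an orbit of a compact group $G\subset O(d)$. There are subgroups $G_i$ generating a dense subgroup of $G$ such that*

$$\int|\Pi_is|^2\,\nu(ds)\le\Delta\qquad\text{for every }i,$$

*where $I-\Pi_i$ is the orthogonal projection onto the vectors fixed by $G_i$.*

For (1), let $G_i$ be generated by the flip of spin $i$, which changes the sign of the coordinates $A\ni i$. Then $\Pi_i$ projects onto those coordinates, and (G) holds with the values (2). Normalizing $\nu$ only adds a constant to $F$.

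Under (G), the function $F$ and the kernels $f_m$ are $G$-invariant. The pairs $(g,S)$ and $(\gamma g,\gamma S)$ have the same law for $\gamma\in G$, so $S$ has law $\nu$. To bound $\eta(f_m)$, we examine the top singular vectors of a flattening:

(i) If one of them is not invariant, some $G_i$ moves it, and the singular value is at most $\Delta^{1/2}$.

(ii) If a singular vector $p$ is invariant, log-concavity bounds the singular value in terms of $\eta(p)$.

(iii) In turn, $\eta(p)$ is controlled by flattenings of $f_m$ with at most half as many row indices.

We start with (ii).

LEMMA 2.4. *Assume* (G) *and $V=1$. Let $p,q$ be symmetric unit tensors of orders $k,l\ge1$, with $p$ invariant under $G$. Then*

$$|\langle f_{k+l},p\otimes q\rangle|\le\kappa^{k+l}\eta(p)^{1/2}.$$

PROOF. Set $P=J_k(p)$, $Q=J_l(q)$ and $Y=\langle\nabla P(g),S\rangle$. Since $P$ is invariant, $Y$ is unchanged when $(g,S)$ is replaced by $(\gamma g,\gamma S)$. Moreover, $\gamma$ maps $\mu_s$ to $\mu_{\gamma s}$. By transitivity, $\mathbf E[Y\mid S]$ is therefore constant. Lemmas 2.1 and 2.2 give

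$$\operatorname{Var}(Y)=\mathbf E[\operatorname{Var}(Y\mid S)]\le\mathbf E[|\nabla^2P(g)\,S|^2]\le\kappa^k\eta(p).$$

As $Q$ is centered with unit variance, it follows that

$$|\mathbf E[QY]|\le\kappa^k\eta(p)^{1/2}. \tag{8}$$

On the other hand, $\mathbf E[QY]=\mathbf E[Q\langle\nabla P,\nabla F\rangle]$. Since $P$ is an eigenfunction of the Ornstein–Uhlenbeck operator with eigenvalue $-k$, Gaussian integration by parts and (5) yield

$$\mathbf E[QY]=\mathbf E\big[F\,(kPQ-\langle\nabla P,\nabla Q\rangle)\big]=\sum_{r=0}^{k\wedge l}(k-r)\,c_{k,l,r}\,\langle f_{k+l-2r},p\otimes_rq\rangle,$$

where the term $r=k$, if present, is zero. By (6) and (7), each term with $1\le r\le k-1$ is at most $k2^{k+l}\eta(p)$ in absolute value. The term $r=0$ is $\langle f_{k+l},p\otimes q\rangle$ times a factor at least one. We conclude from (8) and $\eta(p)\le1$. $\square$

PROPOSITION 2.5. *Assume* (G) *with $V=1$ and $\Delta\le1$. For every $m\ge2$,*

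$$\eta(f_m)\le\kappa^m\Delta^{1/(2m^2)}.$$

PROOF. Fix $m$. Let $\delta=\Delta^{1/2}$, and let $C=\kappa^m\ge1$ be the constant in Lemma 2.4. For $1\le k<m$, let $a_k$ be the norm of the flattening

$$T:(\mathbb R^d)^{\otimes(m-k)}\to(\mathbb R^d)^{\otimes k}$$

of $f_m$. We prove by induction on $k$ that

$$a_k\le C\delta^{1/k^2}. \tag{9}$$

We may assume $a_k>0$. Since $f_m$ is invariant, $T$ intertwines the actions of $G$, so the top eigenspace $\mathcal E$ of $TT^*$ is stable under $G$. For a unit vector $p\in\mathcal E$, put $q=T^*p/a_k$. Then $p$ and $q$ are symmetric unit tensors, and

$$Tq=a_kp,\qquad\langle f_m,p\otimes q\rangle=a_k.$$

*Case 1: $G$ acts nontrivially on $\mathcal E$.* There are $i$, $\gamma\in G_i$ and $p_0\in\mathcal E$ with $\gamma p_0\ne p_0$. Take $p$ proportional to $\gamma p_0-p_0$. The projection $R=I-\Pi_i$ satisfies $R\gamma=R$, whence $R^{\otimes k}p=0$. As a quadratic form, $I-R^{\otimes k}$ is at most the sum of the $k$ commuting projections that apply $\Pi_i$ to a single index. The symmetry of $f_m$ and (6) now give

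$$
\begin{aligned}
a_k^2&\le\big|\big((I-R^{\otimes k})\otimes I^{\otimes(m-k)}\big)f_m\big|^2\le k\,|(\Pi_i\otimes I^{\otimes(m-1)})f_m|^2\\
&\le\mathbf E[|\Pi_i\nabla F|^2]\le\mathbf E[|\Pi_iS|^2]\le\delta^2.
\end{aligned}
$$

This implies (9).

*Case 2: $G$ acts trivially on $\mathcal E$.* Take any unit $p\in\mathcal E$. Lemma 2.4 gives $a_k^2\le C^2\eta(p)$. In particular $k\ge2$, since $\eta(p)=0$ when $k=1$. For unit tensors $u,u'$ of orders $r$ and $k-r$,

$$\langle p,u\otimes u'\rangle=\frac{\langle f_m,u\otimes u'\otimes q\rangle}{a_k}\le\frac{a_r}{a_k}.$$

As $p$ is symmetric, only $r\le k/2$ is needed to compute $\eta(p)$. By the induction hypothesis,

$$a_k^3\le C^2\max_{1\le r\le k/2}a_r\le C^3\delta^{4/k^2},$$

and (9) follows again. $\square$

We can now prove the main result.

THEOREM 2.6. *Assume* (G) *with $0<\Delta<V$. Let $F$ be given by* (4) *for any $\beta\in(0,\infty)$, or let $F$ be the maximum of $\langle g,s\rangle$ over the orbit. Then*

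$$\mathcal D(F)\le\kappa\,V^{1/2}\big(\log(V/\Delta)\big)^{-1/6},$$

*with $\kappa$ universal. In particular,* (3) *holds for every Hamiltonian* (1).

PROOF. Scale so that $V=1$, which only changes $\beta$, and set $L=\log(1/\Delta)$. Since $\mathcal D(F)\le2$, we may assume that $L$ is large. For $\beta<\infty$, Propositions 2.3 and 2.5 give

$$\mathcal D(F)\le2(K+1)^{-1/2}+\kappa^K\exp\Big(-\frac L{8K^2}\Big).$$

Take $K=\lfloor cL^{1/3}\rfloor$, with $c>0$ a small universal constant. The first term is at most $\kappa L^{-1/6}$, and the second at most $\exp(-L^{1/3})$. As $\beta\to\infty$, (4) converges to the maximum pointwise, and is dominated by $|g|$. The convergence thus holds in $L^2$, and the bound passes to the limit. $\square$

COROLLARY 2.7. *Fix $b,D>0$. Consider any sequence of models* (1) *such that $V\to\infty$ and*

$$\Delta\le D,\qquad b\le\beta\le\infty,\qquad\sum_{A:\,|\lambda_A|\ge b}\lambda_A^2\ge bV.$$

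*Then $\operatorname{Var}(F)\ge c(b,D)V$ with $c(b,D)>0$, and $(F-\mathbf E[F])/\operatorname{Var}(F)^{1/2}$ converges to $\mathcal N(0,1)$ in total variation.*

PROOF. It suffices to prove the variance bound for $\beta<\infty$ and nonnegative $\lambda_A$. Fix $A$ with $\lambda_A\ge b$, and fix $i\in A$. Let $Z_\pm$ be the partition function with the term $A$ removed, restricted to $\sigma_A=\pm1$. Set $y=(2\beta)^{-1}\log(Z_+/Z_-)$, which is independent of $g_A$. Then

$$\partial_{g_A}F=\lambda_A\tanh\big(\beta(\lambda_Ag_A+y)\big).$$

As a function of $(g_B)_{B\ni i}$, the variable $y$ is $D^{1/2}$-Lipschitz. It is also odd, as one sees by flipping $\sigma_i$. Hence $\mathbf E[y^2]\le D$. Integration by parts and the symmetry of $g_A$ give

$$\mathbf E[F\,(g_A^2-1)]=\frac{\lambda_A}2\,\mathbf E\Big[|g_A|\sum_\pm\tanh\big(\beta(\lambda_A|g_A|\pm y)\big)\Big].$$

The sum is nonnegative. It is at least $2\tanh(bD^{1/2})$ on the event $\{|y|\le2D^{1/2},\ |g_A|\ge3D^{1/2}/b\}$, whose probability is bounded below in terms of $b$ and $D$. So the left side is at least $c'(b,D)\lambda_A$. Bessel's inequality for the orthogonal variables $g_A^2-1$ proves the variance bound.

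By Theorem 2.6, the standardized variable $X$ converges in law to $\mathcal N(0,1)$. Let $\Phi$ be the standard normal distribution function. Since $F$ is convex, Ehrhard's inequality [12] shows that $u(x)=\Phi^{-1}(\mathbf P(X\le x))$ is concave. These functions converge pointwise to $x$, so their derivatives converge to one almost everywhere. The densities $\Phi'(u)u'$ thus converge to $\Phi'$ almost everywhere, and Scheffé's lemma concludes. $\square$

REMARK 2.8. (a) In (3), $\Delta$ cannot be replaced by $\max_A\lambda_A^2$. On the complete bipartite graph $K_{2,n}$ at zero temperature,

$$F=\max\Big(\sum_{k\le n}|g_k+g_k'|,\ \sum_{k\le n}|g_k-g_k'|\Big).$$

On the scale $n^{1/2}$, its fluctuations are those of the maximum of two independent Gaussian variables.

(b) Theorem 2.6 is optimal up to the exponent of the logarithm. Let the symmetric group act on the canonical basis of $\mathbb R^n$, each $G_i$ being generated by a transposition. Then $V=1$, $\Delta=1/n$, and the maximum is $\max_ig_i$. Its Gumbel limit gives $\mathcal D(F)\ge c(\log n)^{-1/2}$.

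(c) Since $\eta$ is a seminorm, the proof also applies to linear combinations of free energies at several temperatures, or on several orbits satisfying (G). These free energies are therefore asymptotically jointly Gaussian on the scale $V^{1/2}$.

**3. The mean field case.** With a deterministic field, the permutations of the sites may be the only remaining symmetries, and they do not act transitively. We use the transport bound of Lemma 2.1 to compare nearby orbits.

3.1. *Statement of the results.* Let $\Sigma$ be a finite set. Fix finitely many integers $p_l\ge1$ and functions $\varphi_l:\Sigma^{p_l}\to\mathbb R$, into which the temperature is absorbed. Write $[N]=\{1,\dots,N\}$, and for $\sigma\in\Sigma^N$ set

$$-H_N(\sigma)=\sum_lN^{-(p_l-1)/2}\sum_{\mathbf i\in[N]^{p_l}}g_{l,\mathbf i}\,\varphi_l(\sigma_{i_1},\dots,\sigma_{i_{p_l}}).$$

Let $\nu_N$ be any nonzero finite measure on $\Sigma^N$ that is invariant under permutations of the sites. It may contain an external field, a ferromagnetic interaction or a constraint. Put

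$$F_N=\log\int e^{-H_N}d\nu_N,\qquad L_N=\frac1N\sum_{i\le N}\delta_{\sigma_i},$$

where $\sigma$ is a Gibbs sample. Our only assumption is

(H) $\quad\mathbf E\big[|L_N-\mathbf E[L_N]|\big]\to0$.

For Ising spins, (H) says that the magnetization concentrates. It holds trivially when $\nu_N$ fixes $L_N$.

THEOREM 3.1. *Under* (H), *$\mathcal D(F_N)=o(N^{1/2})$. Moreover,*

$$\operatorname{Var}(F_N)\ge N\sum_l\Big(\mathbf E\Big[\int\varphi_l\,dL_N^{\otimes p_l}\Big]\Big)^2. \tag{10}$$

*If* (H) *holds and $\liminf\operatorname{Var}(F_N)/N>0$, the standardized free energy converges to $\mathcal N(0,1)$ in total variation.*

For $h\in\mathbb R^\Sigma$, let $F_N(h)$ be the free energy obtained after multiplying $\nu_N$ by $\exp(\sum_ih(\sigma_i))$.

COROLLARY 3.2. *For any sequence $\nu_N$, the function $h\mapsto N^{-1/2}\mathcal D(F_N(h))$ tends to zero in $L^1_{\mathrm{loc}}(\mathbb R^\Sigma)$. If $N^{-1}\mathbf E[F_N(h)-F_N(0)]$ converges for all $h$, then* (H) *holds at every differentiability point of the limit, hence for almost every $h$.*

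PROOF. Suppose first that the limit $\Lambda(h)$ exists; it is convex. Since $\operatorname{Var}(F_N(h))=O(N)$, for $a\in\Sigma$ and $t\in\mathbb R$ we have, in probability,

$$\frac1N\log\mathbf E\big[e^{tNL_N(a)}\,\big|\,g\big]=\frac{F_N(h+t1_a)-F_N(h)}N\longrightarrow\Lambda(h+t1_a)-\Lambda(h).$$

If $\Lambda$ is differentiable at $h$, Chernoff's bound shows that $L_N\to\nabla\Lambda(h)$ in probability, which gives (H).

In general, the functions $N^{-1}\mathbf E[F_N(h)-F_N(0)]$ are uniformly Lipschitz, so every subsequence has a further subsequence along which they converge. Along it, Theorem 3.1 applies for almost every $h$. Bounded convergence gives the first claim. $\square$

3.2. *Proof of the CLT.* From now on, constants may depend on $\Sigma$, the $\varphi_l$ and the order $m$ of the chaos. Let $\mathcal I$ be the set of pairs $(l,\mathbf i)$, identified with the canonical basis of $\mathbb R^{\mathcal I}$. Write $-H_N(\sigma)=\langle g,s(\sigma)\rangle$. Counting the tuples that meet a given set of sites gives

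$$|s(\sigma)|^2\le\kappa N,\qquad|s(\sigma)-s(\sigma')|^2\le\kappa\,\#\{i:\sigma_i\ne\sigma_i'\}. \tag{11}$$

PROPOSITION 3.3. *Under* (H), *the kernels of $F_N$ satisfy $\eta(f_m)=o(N^{1/2})$ for each fixed $m\ge2$.*

PROOF. STEP 1: *Diagrams.* A diagram $D$ consists of $v(D)$ vertices and a list of numbered edges. Edge $j$ carries a label $l_j$ and an ordered $p_{l_j}$-tuple of vertices, possibly with repetitions. Every vertex occurs in some edge. The incidence multigraph joins an edge to a vertex once for each occurrence. We call $D$ connected, or a tree, when this multigraph is so.

A map $x$ from the vertices to $[N]$ sends edge $j$ to an element $e_j(x)\in\mathcal I$, and these elements determine $x$. Hence

$$u_D=N^{-v(D)/2}\sum_x\bigotimes_je_j(x)$$

is a unit tensor. For large $N$, the orbits of the symmetric group on $\mathcal I^m$ correspond to the finitely many diagrams with edges $1,\dots,m$, up to renaming of vertices. The orbit of $D$ consists of its images under injective maps, so its normalized indicator is within $\kappa N^{-1/2}$ of $u_D$. Since $f_m$ is constant on orbits and $|f_m|\le\kappa N^{1/2}$,

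$$\Big|f_m-\sum_D\langle f_m,u_D\rangle\,u_D\Big|\le\kappa.$$

If $D$ is connected and its edges are split into two nonempty groups, the groups share a vertex. The corresponding flattening of $u_D$ is block diagonal according to the value of $x$ at that vertex. Each block has Euclidean norm $N^{-1/2}$. Thus

$$\eta(u_D)\le N^{-1/2}\qquad\text{for connected }D. \tag{12}$$

It remains to show that $\langle f_m,u_D\rangle=o(N^{1/2})$ when $D$ is disconnected.

STEP 2: *Reduction to a variance bound.* Let $D_1$ be a component of $D$, and $D_2$ the union of the other components. Write $g=m^{-1/2}(g^1+\dots+g^m)$, where $\mathbf g=(g^1,\dots,g^m)$ consists of independent standard Gaussian vectors. Lemma 2.1 applies to $\mathbf g$, with $s$ replaced by its isometric image $m^{-1/2}(s,\dots,s)$. Define

$$X_D=N^{-v(D)/2}\sum_x\prod_{j\in D}g^j_{e_j(x)},$$

and likewise $X_{D_1}$ and $X_{D_2}$. These variables are centered with unit variance, and $X_D=X_{D_1}X_{D_2}$. Since $f_m=(m!)^{-1/2}\mathbf E[\nabla^mF_N]$, one integration by parts in each $g^j$ gives

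$$\mathbf E[F_NX_D]=m^{-m/2}(m!)^{1/2}\langle f_m,u_D\rangle.$$

Now choose an edge $j$ of $D_1$, and set

$$w=\nabla_{g^j}X_{D_1},\qquad Y=\langle w,s(\sigma)\rangle.$$

Neither $w$ nor $X_{D_2}$ depends on $g^j$. Integrating by parts in $g^j$ alone gives $\mathbf E[F_NX_D]=m^{-1/2}\mathbf E[X_{D_2}Y]$. It is therefore enough to prove, for one choice of $j$, that

$$\operatorname{Var}(Y)=o(N). \tag{13}$$

STEP 3: *Components with a cycle.* Choose $j$ on a cycle. Two distinct positions $a,b$ of this edge then carry vertices that are equal, or are joined by a chain of other edges. The vector $w$ is supported on the coordinates with label $l_j$. View it as a matrix $M$, with position $a$ as row index and the remaining positions as column index. The corresponding matrix for $s(\sigma)$ has rank at most $|\Sigma|$, because row $i$ depends on $i$ only through $\sigma_i$. Its nuclear norm is thus at most $\kappa N^{1/2}$, and $|Y|\le\kappa N^{1/2}\|M\|$.

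Let $v=v(D_1)$. Expand $\mathbf E[\operatorname{Tr}((MM^*)^2)]$ as $N^{-2v}$ times a sum over four maps $x_1,\dots,x_4$. The trace forces these maps to agree according to the pairing $\{14,23\}$ at position $a$, and according to $\{12,34\}$ at the other positions of edge $j$. Wick's formula assigns one of three pairings to each other edge, and the maps must agree accordingly on that edge.

Fix these pairings. Every vertex is subject to at least one of them, so its four values can be chosen in at most $N^2$ ways. Along the chain from $a$ to $b$, some vertex is subject to two different pairings, which leaves only $N$ choices there. Hence

$$\mathbf E[\|M\|^4]\le3^mN^{-2v}N^{2v-1}.$$

So $\mathbf E[Y^2]\le\kappa N^{1/2}$, and (13) holds.

STEP 4: *Stability of trees.* Suppose now that $D_1$ is a tree, and let $j$ be any of its edges. We claim that, for any couplings of two standard Gaussian vectors $\mathbf g,\mathbf g'$,

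$$\mathbf E[|\mathbf g-\mathbf g'|^2]=o(N)\quad\Longrightarrow\quad\mathbf E[|w(\mathbf g)-w(\mathbf g')|^2]\to0. \tag{14}$$

For a tree $T$ with a root vertex, define $z_T\in\mathbb R^N$ by

$$z_T(i)=N^{-(v(T)-1)/2}\sum_{x:\,x(\mathrm{root})=i}\ \prod_{k\in T}g^k_{e_k(x)},$$

with $z_T(i)=1$ if $T$ is a single vertex. Each coordinate has second moment one. By hypercontractivity, all its moments are bounded uniformly in $N$. We prove by induction on the number of edges that

$$N^{-1/2}|z_T(\mathbf g)-z_T(\mathbf g')|\to0\qquad\text{in probability}. \tag{15}$$

By the moment bounds, (15) is equivalent to convergence in probability of the difference at an independent uniform coordinate. If the root lies in several edges, $z_T$ is a coordinatewise product of the vectors of smaller trees, and (15) follows.

If the root lies in a single edge $k$, of size $p$, then $z_T$ is $N^{-(p-1)/2}$ times the contraction of the tensor $(g^k_{l_k,\mathbf i})_{\mathbf i}$ with the vectors of $p-1$ smaller trees. Replace these $p$ objects by their primed versions one at a time. In probability, the vectors have norm $O(N^{1/2})$ and change by $o(N^{1/2})$. The tensor has norm $O(N^{1/2})$ as a multilinear form, by the usual net argument, and changes by at most $|\mathbf g-\mathbf g'|=o(N^{1/2})$. Each replacement thus changes $z_T$ by $o(N^{1/2})$, which proves (15).

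Removing edge $j$ from $D_1$ leaves one rooted tree $T_a$ at each of its positions, and $w=\bigotimes_a(N^{-1/2}z_{T_a})$. Hence (14) follows from (15) and the moment bounds.

STEP 5: *Comparison of orbits.* Let $k$ be the number of edges of $D_1$. Then $X_{D_1}$ lies in the $k$th chaos of $\mathbf g$, and its kernel is $(k!)^{1/2}$ times the symmetrization of a copy of $u_{D_1}$. Lemmas 2.1 and 2.2, with (11) and (12), give

$$\mathbf E[\operatorname{Var}(Y\mid\sigma)]\le\kappa N\,\mathbf E[\|\nabla^2X_{D_1}\|^2]\le\kappa N^{1/2}. \tag{16}$$

By permutation invariance, $\mathbf E[Y\mid\sigma]$ is a function $y(L_N)$ of the empirical distribution.

Take independent copies $L,L'$ of $L_N$. Choose configurations with these empirical distributions that differ at $\frac N2\sum_{a\in\Sigma}|L(a)-L'(a)|$ sites, and apply a common uniform permutation to both. Each of the resulting configurations $\sigma,\sigma'$ has the disorder-averaged law of a Gibbs sample, since that law is exchangeable. By (H) and (11),

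$$\mathbf E[|s(\sigma)-s(\sigma')|^2]=o(N). \tag{17}$$

Given $(\sigma,\sigma')$, draw $(\mathbf g,\mathbf g')$ from an optimal coupling of the two conditional laws of the disorder. Both $(\mathbf g,\sigma)$ and $(\mathbf g',\sigma')$ then have the original joint law. In particular, $\mathbf g$ and $\mathbf g'$ are standard Gaussian. Lemma 2.1 and (17) give $\mathbf E[|\mathbf g-\mathbf g'|^2]=o(N)$, so (14) applies. With primes denoting the second copy,

$$|Y-Y'|\le\kappa N^{1/2}|w-w'|+|w'|\,|s(\sigma)-s(\sigma')|.$$

The first term is $o(N^{1/2})$ in $L^2$ by (14). So is the second, by (11), (17) and the bound $\mathbf E[|w'|^4]\le\kappa$. Finally, by (16),

$$2\operatorname{Var}(y(L_N))=\mathbf E[(y(L)-y(L'))^2]\le3\,\mathbf E[(Y-Y')^2]+6\,\mathbf E[\operatorname{Var}(Y\mid\sigma)]=o(N).$$

Together with (16), this proves (13). $\square$

PROOF OF THEOREM 3.1. Apply Proposition 2.3 with $V=\kappa N$, use Proposition 3.3, and let first $N$ and then $K$ tend to infinity. This gives $\mathcal D(F_N)=o(N^{1/2})$.

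Next, $\operatorname{Var}(F_N)\ge|f_1|^2=|\mathbf E[s(\sigma)]|^2$. The $N^{p_l}$ coordinates of $\mathbf E[s(\sigma)]$ with label $l$ add up to $N^{(p_l+1)/2}\mathbf E[\int\varphi_l\,dL_N^{\otimes p_l}]$, so (10) follows from the Cauchy–Schwarz inequality. Convergence in total variation follows from the convexity of $F_N$, as in Corollary 2.7. $\square$

REMARK 3.4. The proof also describes the coexistence of finitely many phases. Suppose that $L_N$ approaches a finite set in probability, and restrict $\nu_N$ to a slowly shrinking neighborhood of each of its points, discarding neighborhoods of mass zero. Every restricted model satisfies (H). By Propositions 2.3 and 3.3, applied to linear combinations, their free energies are asymptotically jointly Gaussian on the scale $N^{1/2}$. Their maximum differs from $F_N$ by a term bounded in probability.

This maximum need not be Gaussian, so (H) cannot be dropped. For example, take $-H_N=\sum_ig_i\sigma_i$, and let $\nu_N$ be uniform on the two constant Ising configurations. Then $N^{-1/2}F_N$ converges in law to the absolute value of a standard Gaussian variable.
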